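\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Inductive Limit Structure]{The Inductive Limit Structure of Finite Symmetry Groups of Simple C*-Algebras}
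\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group act with the weak tracial Rokhlin property on a unital, simple, separable, nuclear, finite, $\cZ$-stable C*-algebra. The algebra is shown to be an inductive limit of invariant subhomogeneous subalgebras if and only if the action lies in the equivariant bootstrap class. This applies to every finite group of monomial automorphisms of a simple noncommutative torus of any dimension. For the cubic and hexic transforms of an irrational rotation algebra, one-dimensional building blocks suffice and circle algebras do not.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

We determine, under the customary freeness assumption, when a finite group of symmetries of a finite classifiable C*-algebra is assembled from symmetries of type I subalgebras (Theorem \ref{main}). The question comes from the irrational rotation algebra $A_\theta$, so we start there.

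Elliott and Evans \cite{EE} showed that $A_\theta$ is an inductive limit of \emph{circle algebras}, by which we mean finite direct sums of algebras $M_n(\C)$ and $M_n(C(\T))$. The finite subgroups of $\mathrm{SL}_2(\Z)$ give automorphisms of $A_\theta$ of orders $2,3,4,6$, known as the flip and the cubic, Fourier and hexic transforms. Walters \cite{W1} proved that the circle algebras can be chosen flip invariant. Elliott's problem, as recorded in \cite{W2}, asks for a Fourier invariant decomposition into circle algebras or, more generally, into type I algebras. The paper \cite{W2} obtains a K-theoretic substitute for such a decomposition when $\theta$ lies in certain dense $G_\delta$ sets.

The Elliott--Evans theorem is now one case of a general fact. A unital, simple, separable, nuclear, finite C*-algebra which absorbs the Jiang--Su algebra $\cZ$ is an inductive limit of subhomogeneous algebras exactly when it satisfies the universal coefficient theorem. This follows from Elliott's models \cite{El} and the classification theorem (see \cite{CGSTW} and its references). We prove the same statement for actions of an arbitrary finite group $G$.

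\begin{dfn}
A $G$-algebra, that is, a C*-algebra with an action $a\mapsto ga$ of $G$, is \emph{inductive} if it has an increasing sequence of separable, invariant, subhomogeneous C*-subalgebras with dense union.
\end{dfn}

Write $T(A)$ for the tracial state space of $A$ and put $\|x\|_2=\sup_{\tau\in T(A)}\tau(x^*x)^{1/2}$. For the algebras considered here, the \emph{weak tracial Rokhlin property} amounts to the existence of positive contractions $z_n\in A$ such that
\begin{equation}\label{rokhlin}
\|z_n^2-z_n\|_2\to0,\qquad \Big\|1-\sum_{g\in G}gz_n\Big\|_2\to0,\qquad \|[z_n,a]\|_2\to0\quad(a\in A).
\end{equation}
When $A$ has a unique trace, this says that the action on the associated hyperfinite II$_1$ factor is outer \cite{Jo}. (In general it is equivalent to strong outerness, by \cite{GHV} together with the preprint \cite{OA}. We do not use this.) Let $\cC$ be the class of unital, simple, separable, nuclear, finite, $\cZ$-stable $G$-algebras satisfying \eqref{rokhlin}.

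\begin{thm}[\textbf{Structure Theorem}]\label{main}
Let $G$ be a finite group and let $A\in\cC$. The following are equivalent.
\begin{enumerate}
\item $A$ is inductive.
\item $A$ has an increasing sequence of invariant type I C*-subalgebras with dense union.
\item $A$ is in the equivariant bootstrap class, that is, it is $KK^G$-equivalent to a separable type I $G$-algebra.
\end{enumerate}
\end{thm}

No assumption is made on the K-theory, on the supply of projections, on the trace simplex, or on the way $G$ moves the traces.

Condition (3) is the equivariant form of the universal coefficient theorem, and it can be checked by soft arguments. Let $A_\Theta$ be a $d$-dimensional noncommutative torus with canonical unitaries $U^x$, $x\in\Z^d$. Call an automorphism \emph{monomial} if it sends each $U^x$ to a scalar multiple of some $U^y$.

\begin{cor}\label{tori}
A simple noncommutative torus of any dimension is inductive for every finite group of monomial automorphisms.
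\end{cor}

The type I form of Elliott's problem is the case $d=2$, $G=\Z_4$. Our proof of Theorem \ref{main} gives no bound on the dimensions of the spectra of the subalgebras. For $A_\theta$ the construction can be done in dimension one.

\begin{cor}\label{rotation}
Let $\theta$ be irrational and let $G\subset\mathrm{SL}_2(\Z)$ be finite. Then $A_\theta$ is the closure of an increasing union of invariant one-dimensional noncommutative CW complexes. If $G$ has order $3$ or $6$, it is not the closure of an increasing union of invariant circle algebras.
\end{cor}

Stacey \cite{St} had ruled out invariant decompositions of the particular Elliott--Evans shape. Whether circle algebras suffice in order four is not addressed here.

Earlier work on inductive limit actions, such as \cite{HR} and \cite{ES}, classifies actions for which a decomposition is given. For noncommutative tori, decompositions were known for the algebras themselves \cite{Ph} and for the crossed products $A_\theta\rtimes G$ \cite{ELPW}. Neither kind gives a decomposition of the action.

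The proof has two halves. Section \ref{models} builds an inductive member of $\cC$ with prescribed $KK^G$-class, unit and traces, and this is the new part of the paper. Elliott's construction starts from a pair of K-groups, which is not enough to specify a $KK^G$-class. We instead attach cells along actual homomorphisms, and then make the resulting algebra simple by a procedure that leaves its $KK^G$-class unchanged. The first step adapts Schochet's geometric resolutions \cite{Sc}. The second descends from the use of point evaluations by Goodearl \cite{Go}, Jiang and Su \cite{JS}, and Dadarlat \cite{Da}.

Section \ref{conjugacy} shows that the model is conjugate to $A$. A classification of strongly outer actions up to cocycle conjugacy by $KK^G$ and traces, for a much larger class of groups, has recently appeared in \cite{Cl}, and we claim no priority for this half. We include a proof of the conjugacy statement we need, so that the paper does not depend on that preprint. The proof follows the method of Schafhauser \cite{S1}, \cite{S2} and of \cite{CGSTW}.

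%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Framework}

The finite group $G$ is fixed, and $H$ ranges over its subgroups. Homomorphisms are equivariant *-homomorphisms unless they are called \emph{plain}. Representations on Hilbert spaces are plain unless they are called covariant. We write $SA=C_0(\R)\otimes A$ and $e(t)=e^{2\pi it}$.

\subsection{The Bootstrap Class}
We use the triangulated category $KK^G$ of \cite{MNe} and write Kasparov products as compositions. For nonseparable $B$, the group $KK^G(A,B)$ is the direct limit over the separable invariant subalgebras of $B$. Recall that
\[
K_*^H(A)=K_*(A\rtimes H)\cong KK^G_*(C(G/H),A).
\]
A class is an \emph{equivalence} if it is invertible, a \emph{weak equivalence} if it is bijective on every $K^H_*$, and \emph{unital} if it preserves $[1]\in K_0^G$. A separable extension with nuclear quotient has an equivariant completely positive section, by averaging, so it has the usual exact sequences.

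Let $\cN$ be the equivariant bootstrap class. By \cite{DEM} and \cite{MNa}, it is the localizing subcategory of $KK^G$ generated by the algebras $C(G/H)$. We need two standard facts.
\begin{itemize}
\item[(K1)] If $A\in\cN$, a weak equivalence induces a bijection on $KK^G(A,-)$. Hence a weak equivalence between members of $\cN$ is an equivalence.
\item[(K2)] An inductive limit $A=\varinjlim A_n$ of separable nuclear $G$-algebras is a homotopy colimit \cite[\S2]{MNe}. Hence compatible classes in $KK^G(A_n,B)$ come from a class in $KK^G(A,B)$, and $A\in\cN$ if all $A_n\in\cN$.
\end{itemize}

Call a $G$-algebra $M$ \emph{rational} if $K_0(M)$ is a $\Q$-vector space and, for all $H$, we have $K_1^H(M)=0$ and the forgetful map $K_0^H(M)\to K_0(M)^H$ is bijective.

\begin{lem}\label{uct}
If $A\in\cN$ and $M$ is rational, then the natural map $KK^G(A,M)\to\Hom_G(K_0(A),K_0(M))$ is bijective.
\end{lem}

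\begin{proof}
The $\Z G$-module $K_0(M)$ is injective. So both sides are cohomological functors of $A$ that turn countable sums into products. They agree on $C(G/H)$ and $SC(G/H)$ by hypothesis.
\end{proof}

\subsection{Representations on Hilbert Modules}
Let $I$ be a separable $G$-algebra. An \emph{$I$-representation} of $A$ is a homomorphism $A\to\mathcal L(\cE)$, where $\cE$ is a countably generated $G$-Hilbert $I$-module. With $\cH_I=\ell^2(\N\times G)\otimes I$ we have $\cE\oplus\cH_I\cong\cH_I$. Every element of $KK^G(A,I)$ is the class $[\phi,\psi]$ of two $I$-representations on one module which agree modulo compact operators.

Let $0\to I\to E\xrightarrow{p}A\to0$ be a separable essential extension with $A$ nuclear, and let $\sigma$ be an $I$-representation of $A$ on $\cE$. Put
\[
i_\sigma(x)=x\oplus\sigma(p(x)),\qquad E_\sigma=\cK(I\oplus\cE)+i_\sigma(E).
\]
This is again an extension of $A$, and $i_\sigma:E\to E_\sigma$ is an equivalence by the five lemma.

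\begin{thm}\label{stable}
Let $A$ be separable and nuclear.
\begin{itemize}
\item[(a)] \textup{(\cite[\S7]{K1})} If the extension $E$ has zero class in $KK^G_1(A,I)$, then $E_\sigma\to A$ is split by a homomorphism for some $\sigma$.
\item[(b)] \textup{(\cite[Theorem 5.4]{GS})} If $[\phi,\psi]=0$, there are an $I$-representation $\sigma$ and invariant unitaries $u_n\in1+\cK$ with $\Ad u_n\circ(\phi\oplus\sigma)\to\psi\oplus\sigma$ pointwise in norm.
\end{itemize}
\end{thm}

The unitaries in \cite{GS} are asymptotically invariant. Averaging and taking polar parts makes them invariant. If $A,\phi,\psi$ are unital, they asymptotically commute with $1\oplus\sigma(1)$, so after compressing we may take $\sigma$ unital. Adding a further summand, we may assume that $\sigma$ acts on $\cH_I$.

\subsection{Sequence Algebras}
For unital simple $B$ with traces, let $B_\infty=\ell^\infty(B)/c_0(B)$, and let $J_B$ be the ideal of sequences with $\|b_n\|_2\to0$. Let $q:B_\infty\to Q_B$ be the quotient by $J_B$. The \emph{tracial completion} $M_B\subset Q_B$ is the C*-algebra of bounded $\|\cdot\|_2$-Cauchy sequences. Its unit ball is $\|\cdot\|_2$-complete. We embed $B$ in all these algebras as constant sequences.

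\begin{thm}\label{tracial}
Let $A,B$ be unital, separable and nuclear, with $B$ simple, finite and $\cZ$-stable.
\begin{itemize}
\item[(a)] \textup{(\cite{CETW})} Each continuous affine map $T(Q_B)\to T(A)$ is induced by a unital plain homomorphism $A\to Q_B$, unique up to unitary equivalence.
\item[(b)] \textup{(\cite[\S2]{CETW})} A unitary of $Q_B$ commuting with a separable self-adjoint set has the form $e(h)$, where $h=h^*\in Q_B$ commutes with that set and $\|h\|\le\frac12$.
\item[(c)] \textup{(\cite[\S7]{TC})} The pairing with traces is an isomorphism $K_0(M_B)\cong\Aff T(B)$.
\end{itemize}
\end{thm}

For $B\in\cC$, condition \eqref{rokhlin} gives a projection $z\in Q_B$ with $\sum_g gz=1$. After reindexing, $z$ commutes with any prescribed separable subset of $Q_B$. In particular the action is outer.

\begin{lem}\label{eqtracial}
Let $A,B\in\cC$.
\begin{itemize}
\item[(a)] If $\gamma:T(B)\to T(A)$ is equivariant, continuous and affine, there is a unital homomorphism $\Phi:A\to Q_B$ with $\tau\Phi=\gamma(\tau|_B)$ for all $\tau\in T(Q_B)$.
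\item[(b)] If unital homomorphisms $\Phi,\Phi':A\to Q_B$ agree on traces, then $\Phi=\Ad e(h)\circ\Phi'$ for an invariant self-adjoint $h\in Q_B$ which commutes with $\Phi(a)$ whenever $\Phi(a)=\Phi'(a)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Take a plain $\Phi_0$ with these traces, and unitaries $u_g$ with $g\Phi_0g^{-1}=\Ad u_g\circ\Phi_0$. Choose $z$ commuting with all translates of $\Phi_0(A)$ and of the $u_g$. Then $\Phi(a)=\sum_g g\big(z\Phi_0(g^{-1}a)\big)$ is equivariant, and it is conjugate to $\Phi_0$ by $\sum_g(gz)u_g$.

(b) Write $\Phi=\Ad u\circ\Phi'$. The unitary $u$ commutes with the invariant algebra $\{\Phi(a):\Phi(a)=\Phi'(a)\}$, so $u=e(h_0)$ with $h_0$ commuting with it too. Put $h=\sum_g g(zh_0)$, where $z$ commutes with both ranges and with the translates of $h_0$.
\end{proof}

For homomorphisms into $B_\infty$ or $Q_B$, write $\phi\sim\psi$ if they are conjugate by an invariant unitary of $B_\infty$. Thus $\Phi\sim\Phi'$ in (b), since $h$ lifts. For maps from a separable algebra into $B_\infty$, approximate conjugacy by invariant unitaries implies $\sim$, by a diagonal argument.

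A function $r:\N\to\N$ tending to infinity acts on both algebras by $r^*(b_n)=(b_{r(n)})$. The next lemma is Gabe's reparametrization argument \cite{Ga}.

\begin{lem}\label{reparam}
Let $\phi$ be a homomorphism from a separable $G$-algebra into $B_\infty$ \textup(or $Q_B$\textup), with $r^*\phi\sim\phi$ for all $r$. Then $\phi\sim\phi'$ for a homomorphism $\phi'$ into $B$ \textup(respectively $M_B$\textup).
\end{lem}

\begin{proof}
Choose representatives $(\phi_n(a))_n$, and measure distances in $\|\cdot\|$ or $\|\cdot\|_2$ respectively. Fix a finite set and $\delta>0$. For all large $m,n$, an invariant unitary conjugates $\phi_m$ to within $\delta$ of $\phi_n$ on that set. Indeed, bad pairs $(m_k,n_k)$ tending to infinity would contradict the hypothesis for any $r$ with $r(n_k)=m_k$. So a subsequence of $(\phi_n)$ can be conjugated to one that is Cauchy on a countable dense set, and this defines $\phi'$.
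\end{proof}

\subsection{K-Theory of the Tracial Completion}
Let $B\in\cC$. By \cite[\S4]{KR} and averaging, for any separable invariant subalgebra of $B_\infty$ there is an invariant positive contraction $k\in J_B$ which commutes with it and is a unit for its part in $J_B$. Multiplying a lift of $z$ by $1-k$ gives a norm-central lift with orthogonal translates. Together with strict comparison \cite{Ro}, this is the form of the Rokhlin property used in \cite[\S5]{HO}, where it is shown that the crossed product is then simple and $\cZ$-stable. The same holds for each $B\rtimes H$.

Let $u_h$ be the canonical unitaries of $B\rtimes H$. Cutting by the projections $gz$ shows that each trace vanishes on $Bu_h$ for $h\ne1$. Thus $T(B\rtimes H)=T(B)^H$.

\begin{lem}\label{Mrational}
If $B\in\cC$, then $M_B$ is rational.
\end{lem}

\begin{proof}
Each trace of $B$ is at most $|H|$ times an $H$-invariant one, so $M_B\rtimes H=M_{B\rtimes H}$. Hence $K_0^H(M_B)=\Aff(T(B)^H)\cong(\Aff T(B))^H$. The forgetful map comes from the regular embedding $M_B\rtimes H\to\End(\ell^2H)\otimes M_B$, and in these terms it is multiplication by $|H|$.

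It remains to show that the unitary group of $M=M_{B'}$ is connected when $B'$ is a matrix algebra over $B\rtimes H$. Regard $M$ as a subalgebra of the von Neumann algebra $W$ generated by $B'$ in the sum of its tracial GNS representations. The norm $\|\cdot\|_2$ extends to $W$. Let $u\in M$ be unitary, and write $u=e(a_0)$ with $a_0\in W$ and $0\le a_0\le1$. Then $L=\overline{(u-1)M(u-1)}$ is an ideal of $C^*(1,a_0)+L$.

Let $a\in a_0+L$ be a positive contraction, so that $v=e(a)\in1+L$. Write $v=e(h)$ in $Q_{B'}$ with $\|h\|\le\frac12$. Then $|h|\le|v-1|$, and $h$ is a norm limit of elements $f(v)hf(v)$ with $f(1)=0$. So $h$ has bounded self-adjoint representatives $h_n\in L$. Since $af(v)\in C^*(v)$, the elements $h$ and $a$ commute modulo $\|\cdot\|_2$-null sequences in $W$. Modulo such sequences $e(a-h)=1$ and $-\frac12\le a-h\le\frac32$, so $a-h$ is a projection. Given $\delta>0$, truncate $a-h_n$ to $[0,1]$ for a large $n$. This gives a positive contraction $a'\in a_0+L$ with
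\[
\|e(a')-1\|_2<\delta,\qquad \|a'-a\|_2<\|e(a)-1\|_2+\delta .
\]

Iterating with summable tolerances gives a self-adjoint $x\in M$ with $e(a_0+x)=1$ which is a $\|\cdot\|_2$-limit of a bounded sequence in $L$. Such limits generate a C*-subalgebra $L'\subset M$ that is stable under multiplication by $a_0$. Therefore $e(a_0+tx)\in u+L'\subset M$ for $0\le t\le1$, and this path joins $u$ to $1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the Models}\label{models}

A \emph{matching} from $A$ to $B$ is a unital equivalence $\kappa\in KK^G(A,B)$ together with an equivariant affine homeomorphism $\gamma:T(B)\to T(A)$ such that
\[
\tau(\kappa_*x)=\gamma(\tau)(x)\qquad(x\in K_0(A),\ \tau\in T(B)).
\]

\begin{thm}\label{model}
Let $A\in\cN$ be unital with $T(A)\neq\emptyset$. Then there are an inductive $B\in\cC$ and a matching from $B$ to $A$.
\end{thm}

An inductive algebra with a chosen defining sequence will be called \emph{filtered}, and the terms of the sequence are its \emph{stages}. A homomorphism is filtered if it sends each stage into a stage. Countable direct sums and tensor products of filtered algebras are filtered, as is $\cK_G=\cK(\ell^2(\N\times G))$. So is the mapping cone
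\[
\Cone(f)=\{(x,y)\in X\oplus C_0((0,1],Y):y(1)=f(x)\}
\]
of a filtered $f:X\to Y$. The limit of a sequence of filtered homomorphisms is filtered by the images of a diagonal sequence of stages. All filtered algebras are nuclear and lie in $\cN$.

\subsection{An AF Algebra Carrying the Traces}

\begin{lem}\label{AF}
Let $G$ act on a metrizable Choquet simplex $\Delta$. Let $K\subset\Aff\Delta$ be a countable dense invariant $\Q$-subspace containing $1$, with the strict order. There is a unital, simple, infinite-dimensional, rational AF $G$-algebra $F$ with $K_0(F)=K$ and $T(F)=\Delta$ equivariantly. Its stages are $F_n=C(G,E_n)$, where $E_n$ is finite-dimensional and $G$ acts by translation.
\end{lem}

\begin{proof}
The group $K$ is a simple dimension group with state space $\Delta$. So $K=K_0(E)$ for a unital AF algebra $E=\overline{\bigcup E_n}$, with $1\in E_n$. Define positive unital $G$-maps
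\[
s_n:K_0(F_n)\to K,\qquad s_n\big((x_g)_g\big)=\frac1{|G|}\sum_g g\cdot x_g .
\]
Passing successively to a subsequence of the $E_n$, we realize $s_n$ by a unital plain homomorphism $\lambda_n:F_n\to E_{n+1}$ which kills the finitely generated group $\ker s_n$. Embed $F_n$ in $F_{n+1}$ by sending $a$ to the function $g\mapsto\lambda_n(g^{-1}a)$, and let $F$ be the limit.

The maps $s_n$ are compatible and induce an injection $K_0(F)\to K$. Every positive element of $K$ is the image of a positive element, so this is an order isomorphism. Finally $K_1^H(F_n)=0$ and $K_0^H(F_n)=K_0(F_n)^H$, since $G$ permutes the simple summands of $F_n$ freely. These identities pass to the limit.
\end{proof}

Evaluation at $1\in G$ identifies homomorphisms into $F_n$ with plain homomorphisms into $E_n$. We shall use this several times.

\subsection{Attaching Cells}

\begin{lem}\label{cells}
Let $X$ be filtered, $N\in\cN$ and $\nu\in KK^G(SX,N)$. Then $\nu$ is the composite of a filtered homomorphism $SX\to Y$ and an equivalence from $Y$ to $N$.
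\end{lem}

\begin{proof}
Add to $X$ countably many direct summands $C(G/H)$ and $SC(G/H)$, and extend $\nu$ so that it is surjective on every $K_*^H$. It remains to kill the kernels.

Fix $j\in\{0,1\}$, and let $x\in K_j^H(SX)\cong K_1^H(S^jX)$ satisfy $\nu_*x=0$. It is represented by an $H$-invariant unitary, hence by an $H$-equivariant homomorphism $\phi:C_0(\R)\to\End(V)\otimes S^jX_n$. Here $X_n$ is a stage and $V$ is a finite-dimensional unitary $G$-module. The corresponding $KK^G$-class is that of the homomorphism
\[
SC(G/H)\to\End(\ell^2(G/H)\otimes V)\otimes S^jX_n,\qquad t\otimes\delta_{gH}\mapsto\delta_{gH}\otimes g\phi(t).
\]
The orthogonal sum of these maps over all $H$ and $x$ is a filtered homomorphism $f:P\to\cK_G\otimes S^jX$, where $P$ is a countable direct sum of algebras $SC(G/H)$.

The Bott unitary over the $3$-sphere defines a homomorphism $C_0(\R)\to M_2(C_0(\R^3))$ which is an equivalence. It gives a filtered homomorphism $b:SX\to\cK_G\otimes S^3X$ which is also an equivalence. Put $X'=S^{1-j}\Cone(f)$. Then the Puppe sequence of $f$ contains
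\[
S^{3-j}P\xrightarrow{\ S^{3-j}f\ }\cK_G\otimes S^3X\xrightarrow{\ i\ }SX',
\]
where $i$ is a filtered inclusion. The class $\nu[b]^{-1}[S^{3-j}f]$ vanishes on each summand, so it is zero. Hence $\nu=\nu'[ib]$ for some $\nu'\in KK^G(SX',N)$. Moreover $ib$ kills all the classes $x$.

Repeat this step, alternating $j=0$ and $j=1$, and let $Y$ be the limit of $SX\to SX'\to\cdots$. By (K2) the classes $\nu,\nu',\dots$ come from a class in $KK^G(Y,N)$. This class is a weak equivalence, so it is an equivalence by (K1).
\end{proof}

\subsection{Producing the Unit}
Let $\pi:D\to F'$ be a unital homomorphism from a subhomogeneous algebra to a finite-dimensional one. Say that $\pi$ is \emph{connected} if each irreducible representation of $D$ is contained in a finite-dimensional unital representation homotopic to $\lambda\pi$, for some representation $\lambda$ of $F'$.

\begin{lem}\label{unital}
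Let $A\in\cN$ be unital, let $F$ be as in Lemma \ref{AF}, and let $\mu\in KK^G(A,F)$ be unital. There are a unital filtered algebra $D$, a unital homomorphism $\pi:D\to F$, and a unital equivalence $\kappa\in KK^G(D,A)$ with $\mu\kappa=[\pi]$. For all large $n$, $\pi$ restricts to a connected homomorphism $D_n\to F_n$.
\end{lem}

\begin{proof}
We first ignore units. Let
\[
R=\{f\in C_0((0,1],M_2):f(1)\text{ is diagonal}\},
\]
which is Cuntz's algebra $q\C$. The character $f\mapsto f(1)_{11}$ is an equivalence. So is the homomorphism $R\to M_2(C_0(\R^2))$ determined by the Bott projection and a constant projection. Thus $F$, $R\otimes F$ and $M_2(S^2F)$ are identified in $KK^G$.

Complete $\mu$ to an exact triangle $SN\to A\to F\to N$. By Lemma \ref{cells}, the last arrow is isomorphic to the class of a filtered homomorphism $R\otimes F\to M_2(S^2F)\to Y$. Let $D^0$ be its mapping cone, and let $\pi$ be the surjection $D^0\to R\otimes F\to F$. Comparing triangles gives an equivalence $\kappa^0\in KK^G(D^0,A)$ with $\mu\kappa^0=[\pi]$.

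The stage $D^0_n$ is the mapping cone of a map $R\otimes F_n\to Y_{m(n)}$. It maps onto $F_n$ and embeds in $C_0((0,1],M_2(F_n)\oplus Y_{m(n)})$. So each of its irreducible representations is contained in a finite-dimensional representation homotopic to zero.

Next we enlarge the kernel $I=\ker\pi$. Let $\chi$ be a unital regular covariant representation of $F$ on a separable Hilbert space $\cH$. Let $\cH_n$ be increasing finite-dimensional subspaces with dense union, with $\cH_n$ invariant under $G$ and $\chi(F_n)$. Put $V=\C\oplus\cH\oplus\cH$ and $V_n=\C\oplus\cH_n\oplus\cH_n$. Write ${}^+$ for the adjunction of a new unit. In the multiplier algebra of $\cK(V)\otimes(D^0)^+$ set
\[
i(d)=d\oplus(\chi\pi(d)\otimes1)\oplus0,\qquad D^1=\cK(V)\otimes I+i(D^0).
\]
The map $\pi$ extends to $D^1$ with kernel $\cK(V)\otimes I$, and $i$ is an equivalence by the five lemma. The algebra $D^1$ is filtered by
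\[
D^1_n=\End(V_n)\otimes(I\cap D^0_n)+i(D^0_n).
\]
Indeed, compression to $V_n$ identifies $D^1_n$ with the subhomogeneous algebra
\begin{equation}\label{stage}
\{y\in\End(V_n)\otimes(D^0_n)^+:\ \pi^+(y)=a\oplus\chi(a)|_{\cH_n}\oplus0\ \text{ for some }a\in F_n\}.
\end{equation}

Let $x=(\kappa^0_*)^{-1}[1_A]$. For large $n$ we may regard $x$ as an element of $K_0^G(D^0_n)$ with $\pi_*x=[1_F]$ in $K_0^G(F_n)$. Each finite-dimensional $G$-module embeds in $\cH_n$ for large $n$. So we can write $x=[p]-[\cH_n]$ with an invariant projection $p\in\End(V_n)\otimes(D^0_n)^+$.

The projections $\pi^+(p)$ and $1_F\oplus1\oplus0$ have the same $K_0^G$-class in a finite-dimensional algebra. They are therefore conjugate by an invariant unitary, which is an exponential and lifts. After conjugating, $p$ lies in \eqref{stage} and $\pi(p)=1_F$. Write $[p]=i_*x'$ in $K_0^G(D^1_n)$. In $K_0^G((D^0_n)^+)=K_0^G(D^0_n)\oplus R(G)$, the first component of $i_*x'$ is $x'$ and that of $[p]$ is $x$. Hence $[p]=i_*x$.

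As an element of $D^1$, the projection $p$ is full, because it maps to $1_F$ and is a unit for $\cK(\cH\ominus\cH_n)\otimes I$. So $D=pD^1p$, with stages $D_m=pD^1_mp$ for $m\ge n$, has the required equivalence $\kappa$.

Finally, by \eqref{stage} each irreducible representation of $D_m$ is contained in the restriction of $\id\otimes\sigma_1^+$, where $\sigma_t$ is a path of finite-dimensional representations of $D^0_m$ with $\sigma_0=0$. Compress $\id\otimes\sigma_t^+$ to the range of $p$, which varies continuously with $t$. This gives a path of unital representations of $D_m$ starting at a multiple of $\chi\pi(\cdot)|_{\cH_m}$.
\end{proof}

\subsection{Forcing Simplicity}

\begin{prop}\label{simple}
Let $F$ be as in Lemma \ref{AF} and let $D$ be unital and filtered. Suppose $\pi:D\to F$ restricts to connected homomorphisms $D_n\to F_n$ for all large $n$. Then there are a unital simple inductive $B$ satisfying \eqref{rokhlin}, a unital equivalence $j\in KK^G(D,B)$, and an equivariant affine homeomorphism $\gamma:T(F)\to T(B)$ with
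\[
\gamma(\tau)(j_*x)=\tau(\pi_*x)\qquad(x\in K_0(D),\ \tau\in T(F)).
\]
\end{prop}

\begin{proof}
\emph{Building blocks.} Let $\chi$ be a finite-dimensional unital covariant representation of $F_n$ on $\cH_\chi$. Put $L=\End(\C\oplus\cH_\chi)$, and define $\hat\chi:F_n\to L\otimes F_n$ by $\hat\chi(a)=a\oplus(\chi(a)\otimes1)$. Let $B(n,\chi)$ be the algebra of triples
\begin{equation}\label{block}
\begin{gathered}
(x,f,a)\in(L\otimes D_n)\oplus C([0,1],L\otimes F_n)\oplus F_n,\\
f(0)=(\id\otimes\pi)(x),\qquad f(1)=\hat\chi(a).
\end{gathered}
\end{equation}
(For trivial $G$, $D_n=\C$ and $F_n$ a matrix algebra, these are prime dimension drop algebras.) The map $\epsilon(x,f,a)=a$ is onto $F_n$.

The block $Z=B(n,0)$ is the mapping cylinder of $\pi|_{D_n}$. Let $I$ be the kernel of $\epsilon$ on $Z$. Then $B(n,\chi)\subset L\otimes Z$, and the kernel of $\epsilon$ on $B(n,\chi)$ is $L\otimes I$. By the five lemma, the unital embedding
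\[
\iota:B(n,\chi)\to B(n,\chi\oplus\chi'),\qquad\iota(b)=b\oplus(\chi'\epsilon(b)\otimes1),
\]
is an equivalence. It commutes with $\epsilon$. In particular $D_n\to Z\to B(n,\chi)$ is a unital equivalence whose composite with $\epsilon$ is $\pi$. We record two properties of the blocks.

(I) An irreducible representation of $B(n,\chi\oplus\chi')$ either factors through $\epsilon$ or is the restriction of $\id\otimes\omega$ for a representation $\omega$ of $Z$. So its composite with $\iota$ has a summand of the form $\lambda\epsilon$ whose complement has relative dimension at most $(1+\dim\chi)/(1+\dim\chi+\dim\chi')$.

(II) The map $\epsilon$ is connected. Indeed, an irreducible representation of $B(n,\chi)$ is contained in one given by the coordinate $x$ or by a value $f(t)$. As $\pi$ is connected, one of the first kind is contained in a representation that deforms to one given by $f(0)$. Now slide $t$ to $1$.

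\smallskip
\emph{Connecting maps.} We construct blocks $B_k=B(n_k,\chi_k)$, with their maps $j_k:D_{n_k}\to B_k$ and $\epsilon_k:B_k\to F_{n_k}$, and unital embeddings $\varphi_k:B_k\to B_{k+1}$. Fix a dense sequence in each block as it appears. Suppose $B_k$ is given and put $\eta_k=2^{-k}$.

Choose a finite-dimensional unital covariant representation $\sigma_k$ of $B_k$ with $\|\sigma_k(b)\|\ge\frac12\|b\|$ for the images $b$ of the first $k$ terms of the first $k$ dense sequences. By (II) there is a path $\lambda_t$ of unital representations of $B_k$ such that $\lambda_1$ contains $\sigma_k$ and $\lambda_0=\lambda\epsilon_k$. Since $F$ is simple and infinite-dimensional, we can choose $n=n_{k+1}>n_k$ so that each irreducible representation of $F_n$ has dimension at least $\eta_k^{-1}\dim\lambda$ and contains $\lambda$ on restriction to $F_{n_k}$.

View $\epsilon_k:B_k\to F_n$ as a plain homomorphism into $E_n$. In each simple summand of $E_n$, replace one copy of $\lambda_0$ by $\lambda_t$. This gives a path of unital homomorphisms $\epsilon^t:B_k\to F_n$ with $\epsilon^0=\epsilon_k$. Every irreducible representation of $F_n$, composed with $\epsilon^1$, contains some $\sigma_k\circ g$, which is unitarily equivalent to $\sigma_k$.

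Choose a covariant representation $\chi$ of $F_n$ whose restriction to $F_{n_k}$ contains $\chi_k$ as a covariant summand. Then $\iota$ followed by inclusion is an embedding
\[
s:B_k\to B(n,\chi),\qquad s(b)=(x_b,f_b,\epsilon^0(b)).
\]
Concatenate $f_b$ with the path $t\mapsto\hat\chi(\epsilon^t(b))$, and replace the last coordinate by $\epsilon^1(b)$. The result is a unital embedding $s'$ homotopic to $s$, with $\epsilon s'=\epsilon^1$. Finally choose $\chi'$ so large that the bound in (I) is at most $\eta_k$, and put $\chi_{k+1}=\chi\oplus\chi'$ and $\varphi_k=\iota s'$. Then:
\begin{enumerate}
\item $\varphi_kj_k$ is homotopic to $j_{k+1}|_{D_{n_k}}$, and $\epsilon_{k+1}\varphi_k$ is homotopic to $\epsilon_k$;
\item every irreducible representation of $B_{k+1}$, composed with $\varphi_k$, contains $\sigma_k$;
\item $\|\tau\epsilon_{k+1}\varphi_k-\tau\epsilon_k\|\le2\eta_k$ for all $\tau\in T(F_{n_{k+1}})$;
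\item for each $\tau\in T(B_{k+1})$ there is $\tau_k\in T(F_{n_{k+1}})$ with $\|\tau\varphi_k-\tau_k\epsilon_{k+1}\varphi_k\|\le2\eta_k$.
\end{enumerate}
Here (2) and (4) follow from (I). For (4), note that the traces with the stated property form a closed convex set, which contains the normalized traces of the irreducible representations.

\smallskip
\emph{The limit.} Let $B=\varinjlim B_k$, and suppress the maps $\varphi_k$. By (1) and (K2), the $j_k$ come from a class $j\in KK^G(D,B)$. It is a unital weak equivalence, hence an equivalence. By (2), a nonzero representation of $B$ shrinks norms by a factor of at most two on a dense set, so it is injective. Thus $B$ is simple.

By (3), the formula $\gamma(\tau)(b)=\lim_k\tau\epsilon_k(b)$, for $b\in\bigcup B_k$, defines a continuous affine equivariant map $T(F)\to T(B)$, and
\[
\|\gamma(\tau)|_{B_k}-\tau\epsilon_k\|\le4\eta_k.
\]
Since each $\epsilon_k$ is onto $F_{n_k}$, the map $\gamma$ is injective. Given $\tau\in T(B)$, take the traces $\tau_k$ from (4), extend them to states of $F$, and let $\tau'\in T(F)$ be a cluster point. By (3) and (4), $\|\tau|_{B_l}-\tau'\epsilon_l\|\le4\eta_l$ for all $l$, so $\tau=\gamma(\tau')$. The formula for the pairing follows from (1) and $\epsilon_kj_k=\pi$.

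For \eqref{rokhlin}, lift the central projection $\delta_1\otimes1\in C(G,E_n)$ to a positive contraction $z\in B(n,\chi)$ at step $k$, and put $z_k=\iota(z)$. The elements $z^2-z$, $1-\sum_g gz$ and $[z,s'(b)]$ lie in $\ker\epsilon$. By (I), each $y\in\ker\epsilon$ satisfies $\|\iota(y)\|_2\le\eta_k^{1/2}\|y\|$. So $(z_k)$ satisfies \eqref{rokhlin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Apply Lemma \ref{AF} with $\Delta=T(A)$ and with $K$ containing the range of the pairing $K_0(A)\to\Aff T(A)$. By Lemma \ref{uct} this pairing is induced by a class $\mu\in KK^G(A,F)$. It is unital because $K_0^G(F)$ injects into $K_0(F)$. Lemma \ref{unital} and Proposition \ref{simple} now give a unital simple inductive $B$ satisfying \eqref{rokhlin}, and a matching $(\kappa j^{-1},\gamma)$ from $B$ to $A$.

Replace $B$ by $B\otimes\cZ$, with the trivial action on $\cZ$. All these properties persist, since $\cZ$ is simple, inductive and monotracial and $\C\to\cZ$ is an equivalence \cite{JS}.
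\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conjugacy of Matching Actions}\label{conjugacy}

\begin{thm}\label{classify}
If $A,B\in\cC\cap\cN$ and there is a matching from $A$ to $B$, then $A$ and $B$ are equivariantly isomorphic.
\end{thm}

\subsection{Absorption}
Let $A,B\in\cC$, and let $\Phi:A\to Q_B$ be a unital homomorphism. With $J=J_B$ and $E=q^{-1}(\Phi(A))$ we have an extension
\begin{equation}\label{ext}
0\to J\to E\xrightarrow{\ p\ }A\to0 .
\end{equation}

\begin{lem}\label{dominate}
Let $V$ be a finite-dimensional unitary $G$-module, and let $\rho:A\to\End(V)\otimes J$ be equivariant and completely positive. For each finite $X\subset E$ and $\delta>0$ there is an invariant row $v\in V^*\otimes J$ with $\|v^*xv-\rho(p(x))\|<\delta$ for $x\in X$.
\end{lem}

\begin{proof}
Assume that $X$ is invariant, and fix a pure state $\omega$ of $A$. By nuclearity, $\rho$ approximately factors through matrix algebras. The GNS representation of $\omega$ is faithful, and its range contains no nonzero compact operator. So by the matrix form of Glimm's lemma, $\rho$ is approximated on $p(X)$ by a map
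\begin{equation}\label{elementary}
\psi(a)=\sum_{i,j}\omega\big(p(d_i)^*a\,p(d_j)\big)\,c_i^*c_j,\qquad d_i\in E,\quad c_i\in V^*\otimes J.
\end{equation}
Fix a positive contraction $k\in J$ which is nearly a unit for the entries of the $c_i$.

Let $\eta>0$ be small, and let $b$ range over the elements $d_i^*x\,g(d_j)$ with $x\in X$, $g\in G$. Apply excision of $\omega$ \cite{AAP}, and then Kishimoto's lemma on outer automorphisms \cite[Lemma 1.1]{Ki} in successively smaller hereditary subalgebras. This gives a positive contraction $h\in E$ with $\|p(h)\|=1$ such that, modulo $J$,
\[
\|h(b-\omega p(b))h\|<\eta,\qquad\|hb\,g(h)\|<\eta\quad(g\neq1).
\]
Cutting $h$ by the complement of an invariant quasicentral approximate unit of $J$, we arrange that these inequalities hold in $E$.

The element $h'=(h-1+\eta)_+$ has full image in $Q_B$, because $A$ is simple. So the traces of its representatives are eventually bounded below, uniformly on $T(B)$. The traces of the representatives of $k$ tend uniformly to zero. Strict comparison in $B$ \cite{Ro}, applied in each coordinate, gives $y\in J$ with $y^*y=k$ and with coordinates $y_n\in\overline{h'_nB}$. Thus $\|hy-y\|\le\eta$.

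Put $w=\sum_id_iyc_i$. For $x\in X$ and $g\ne1$ we get $w^*xw\approx\psi(p(x))$ and $w^*x\,g(w)\approx0$. So $v=|G|^{-1/2}\sum_g g(w)$ satisfies
\[
v^*xv\approx\frac1{|G|}\sum_g g\psi(g^{-1}p(x))\approx\rho(p(x)).\qedhere
\]
\end{proof}

Call a separable unital invariant $E'\subset E$ \emph{admissible} if $p(E')=A$, the ideal $I=E'\cap J$ is nonzero, and Lemma \ref{dominate} holds with $(E',I)$ in place of $(E,J)$. The last condition forces $I$ to be essential in $E'$. It need only be checked on the averages of countably many maps \eqref{elementary}. So, by adjoining the necessary rows repeatedly, every separable subset of $E$ lies in an admissible subalgebra.

\begin{lem}\label{absorb}
Let $E'$ be admissible, and let $\sigma$ be a unital $I$-representation of $A$ on $\cH_I$.
\begin{itemize}
\item[(a)] There are invariant unitaries $U_n:I\oplus\cH_I\to I$ such that $U_ni_\sigma(x)U_n^*-x$ lies in $I$ and tends to zero, for each $x\in E'$.
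\item[(b)] There is an isomorphism $E'_\sigma\to E'$ of extensions of $A$ with class $[i_\sigma]^{-1}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We follow Arveson's proof of Voiculescu's theorem \cite{Ar}. Let $\sigma^\infty$ be the infinite repeat of $\sigma$, regarded as acting on $\cH_I$, and put $\tilde\sigma=\sigma^\infty p$. Let $X_j\subset E'$ be increasing finite self-adjoint sets containing $1$, whose union is dense and meets $I$ densely. Fix a small $\delta>0$.

An invariant quasicentral approximate unit gives invariant positive finite matrices $k_j$ over $I$ such that $\sum k_j^2=1$ strictly and $\|[k_j,\tilde\sigma(x)]\|<\delta2^{-j}$ for $x\in X_j$. By Lemma \ref{dominate}, choose successively invariant $v_j\in\cK(\cH_I,I)$ with
\[
\|v_i^*xv_j-\delta_{ij}k_j\tilde\sigma(x)k_j\|<\delta4^{-j},\qquad\|v_j^*y\|<2^{-j}
\]
for $i\le j$, $x\in X_j$ and $y\in X_j\cap I$. For the terms with $i<j$ and for the last inequality, include the elements $x^*v_iv_i^*x$ and $yy^*$ of $I$ in the finite set.

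Then $v=\sum v_j$ converges strictly. The difference $v^*xv-\tilde\sigma(x)$ is compact for all $x$, and it is $O(\delta)$ on $X_1$. Normalize $v$ to be an isometry. Then $xv-v\tilde\sigma(x)$ is compact, and it is small when $x,x^*x\in X_1$. Up to errors of this kind, the representation of $E'$ on $I$ is the direct sum of its compression to $(1-vv^*)I$ and $\tilde\sigma$. Since $\sigma^\infty\oplus\sigma\cong\sigma^\infty$, this proves (a).

(b) By (a) there is an isomorphism of extensions $\beta:E'_{\sigma^\infty}\to E'$ implemented by a unitary. Conjugating the first summand by the inverse unitary gives the first arrow of
\[
E'_\sigma\to E'_{\sigma^\infty\oplus\sigma}\cong E'_{\sigma^\infty}\xrightarrow{\ \beta\ }E'.
\]
The composite of this isomorphism with $i_\sigma$ is $\beta\zeta\beta^{-1}$, where $\zeta$ is the endomorphism of $E'_{\sigma^\infty}$ that adds a copy of $\sigma$ and renumbers. Since $\zeta i_{\sigma^\infty}=i_{\sigma^\infty}$, we have $[\zeta]=1$.
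\end{proof}

\subsection{Lifting}
A \emph{section} of \eqref{ext} is a unital homomorphism $\phi:A\to E$ with $p\phi=\id$.

\begin{prop}\label{lift}
\textup{(a)} Every unital $\xi\in KK^G(A,E)$ with $[p]\xi=1$ is the class of a section.

\textup{(b)} If two sections satisfy $[\phi,\psi]=0$ in $KK^G(A,J)$, or equivalently $[\phi]=[\psi]$ in $KK^G(A,E)$, then $\phi\sim\psi$.
\end{prop}

\begin{proof}
Pass to an admissible $E'$ over which the data are defined and the hypotheses hold.

(a) Since $[p]$ has a right inverse, the extension has zero class. By Theorem \ref{stable}(a), some $E'_\sigma$ has a splitting $\lambda$, possibly not unital. The difference $[i_\sigma]\xi-[\lambda]$ comes from a class $[\sigma_1,\sigma_2]\in KK^G(A,I)$. Replacing $(\lambda,\sigma)$ by $(\lambda\oplus\sigma_1,\sigma\oplus\sigma_2)$, we get $[\lambda]=[i_\sigma]\xi$.

The invariant projections $\lambda(1)$ and $i_\sigma(1)$ differ by a compact operator. Their relative class in $K_0^G(I)$ vanishes, since $\xi$ is unital and the extension splits. Apply Theorem \ref{stable}(b) to the algebra $\C$. After a common projection is added, the two become conjugate by an invariant unitary in $1+\cK$. Enlarge the added projection so that its range is $\cH_I$, and add a unital representation of $A$ on that range to both $\lambda$ and $\sigma$. After conjugating $\lambda$ we have $\lambda(1)=i_\sigma(1)$. Compressing to this projection makes $\lambda$ and $\sigma$ unital. Now compose $\lambda$ with the isomorphism of Lemma \ref{absorb}(b).

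(b) Take a unital $\sigma$ and unitaries $u_n$ from Theorem \ref{stable}(b), and take $U_n$ from Lemma \ref{absorb}(a). The invariant unitaries $U_nu_nU_n^*\in1+I$ approximately conjugate $\phi$ to $\psi$.
\end{proof}

\subsection{Proof of Theorem \ref{classify}}
Let $(\kappa,\gamma)$ be the matching.

\smallskip
\emph{Step 1: a homomorphism.} Take $\Phi:A\to Q_B$ inducing $\gamma$, as in Lemma \ref{eqtracial}(a). Each $r^*\Phi$ has the same traces. So by Lemmas \ref{eqtracial}(b) and \ref{reparam} we may assume $\Phi(A)\subset M_B$. By Lemmas \ref{uct} and \ref{Mrational} and Theorem \ref{tracial}(c), $[\Phi]$ equals the image of $\kappa$ in $KK^G(A,M_B)$. Put
\begin{align*}
P&=\{(b,f,a)\in B\oplus C([0,1],M_B)\oplus A:\ f(0)=b,\ f(1)=\Phi(a)\},\\
P'&=\{(b,f,a)\in B_\infty\oplus C([0,1],Q_B)\oplus A:\ f(0)=q(b),\ f(1)=\Phi(a)\}.
\end{align*}

The extension $0\to SM_B\to P\to B\oplus A\to0$ has boundary map given by the difference of the two maps into $M_B$. Hence $(\kappa,1_A)$ lifts to a class in $KK^G(A,P)$. The lift is unital because $K_1^G(M_B)=0$. The inclusion $E\to P'$ by constant paths is a weak equivalence, since $J\to\Cone(q)$ is one. By (K1), the image of our lift under $P\subset P'$ comes from a unique $\xi\in KK^G(A,E)$. It is unital and satisfies $[p]\xi=1$, and its image in $KK^G(A,B_\infty)$ is that of $\kappa$.

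Each $r^*$ acts compatibly on $E$ and $P'$ and fixes $P$ pointwise, so it fixes $\xi$. By Proposition \ref{lift} there is a section $\phi$ of class $\xi$, and $r^*\phi\sim\phi$ for all $r$. Lemma \ref{reparam} gives a unital homomorphism $\varphi:A\to B$ with $\varphi\sim\phi$. It induces $\gamma$ on traces. It agrees with $\kappa$ on each $K_*^H$, because $K_*^H(B)$ injects into $K_*^H(B_\infty)$. Therefore $[\varphi]$ is an equivalence.

\smallskip
The remaining two steps follow \cite{S2}.

\smallskip
\emph{Step 2: cancellation.} Let $B'\in\cC$, and let $\psi,\psi':B\to B'_\infty$ be unital homomorphisms with $\psi\varphi\sim\psi'\varphi$. We claim that $\psi\sim\psi'$.

We may assume $\psi\varphi=\psi'\varphi$. Then $q\psi$ and $q\psi'$ agree on traces, since $\gamma$ is injective. Take $h$ from Lemma \ref{eqtracial}(b), and lift it to an invariant self-adjoint $\tilde h\in B'_\infty$. Both $\psi$ and $\psi''=\Ad e(\tilde h)\circ\psi'$ are sections of the extension $q^{-1}(q\psi(B))$. As $h$ commutes with $q\psi\varphi(A)$, the maps $\Ad e(t\tilde h)\circ\psi\varphi$ form a homotopy from $\psi\varphi$ to $\psi''\varphi$ inside this extension. Since $[\varphi]$ is invertible, $[\psi]=[\psi'']$, and Proposition \ref{lift}(b) applies.

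\smallskip
\emph{Step 3: an inverse.} By Lemma \ref{eqtracial} there is a unital $\Psi:B\to Q_A$ such that $\Psi\varphi$ is the inclusion of $A$. The extension $E_\Psi=q^{-1}(\Psi(B))$ of $B$ contains $A$. Let $\iota:A\to E_\Psi$ be the inclusion. Proposition \ref{lift}(a) gives a section $\psi$ of class $[\iota][\varphi]^{-1}$. As $E_\Psi$ splits, $[\psi\varphi,\iota]=0$ in $KK^G(A,J_A)$, so $\psi\varphi\sim\iota$.

Consequently $(r^*\psi)\varphi\sim\iota\sim\psi\varphi$, and Step 2 gives $r^*\psi\sim\psi$ for all $r$. By Lemma \ref{reparam} we may assume $\psi(B)\subset A$. Now $\psi\varphi\sim\id_A$, so $\varphi\psi\varphi\sim\varphi$, and Step 2 gives $\varphi\psi\sim\id_B$. Both composites are thus approximately inner through invariant unitaries. Elliott's intertwining argument yields an isomorphism $A\to B$ which is a pointwise limit of equivariant maps. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
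\section{Proof of Structure Theorem and Corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
Subhomogeneous algebras are of type I, so (1) implies (2). By (K2), (2) implies (3). Assume (3). Theorem \ref{model} gives an inductive $B\in\cC$ and a matching from $B$ to $A$. Both algebras are in $\cN$, so they are equivariantly isomorphic by Theorem \ref{classify}. Hence $A$ is inductive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tori}]
A simple $A_\Theta$ is nuclear and has a unique trace. It is a limit of circle algebras \cite{Ph}, hence $\cZ$-stable \cite{Wi}.

Suppose that $g\in G$, with linear part $T\in\mathrm{GL}_d(\Z)$, is implemented in the II$_1$ factor by a unitary $w=\sum c_xU^x$. The identity $g(U^y)w(U^y)^*=w$ shows that $|c_x|$ is constant on the cosets of $(T-1)\Z^d$. Since $c\in\ell^2$, this forces $T=1$. Comparing coefficients then gives $g=\Ad U^x$ whenever $c_x\ne0$. So $U^{|G|x}$ is central, and simplicity gives $x=0$ and $g=1$. The action on the factor is therefore outer, and $A_\Theta\in\cC$.

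The group $G$ normalizes the gauge action, so $\Gamma=\R^d\rtimes G$ acts on $A_\Theta$. Let $\Gamma$ act on $C([0,1],A_\Theta)$, with $v\in\R^d$ acting at the point $t$ by the gauge automorphism of $tv$. The evaluations at $0$ and $1$ are $G$-homotopy equivalences. Since $\Gamma$ is amenable and almost connected with maximal compact subgroup $G$, restriction from $KK^\Gamma$ to $KK^G$ is bijective \cite[\S5]{K2}. So the evaluations are $KK^\Gamma$-equivalences. Taking crossed products by $\R^d$, we find that $A_\Theta\otimes C_0(\widehat{\R^d})$ is $KK^G$-equivalent to $A_\Theta\rtimes\R^d$.

The latter algebra is of type I. Indeed, in an irreducible representation the lattice $\Z^d$ acts by scalars. After twisting by a character of $\R^d$ we get a representation of $A_\Theta\rtimes\T^d\cong\cK$ with the same range. Tensor once more with $C_0(\widehat{\R^d})$ and apply equivariant Bott periodicity. This shows $A_\Theta\in\cN$, and Theorem \ref{main} applies.
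\end{proof}

\begin{proof}[Proof of Corollary \ref{rotation}]
We have just seen that $A_\theta\in\cC\cap\cN$. The evaluation maps of the continuous field $\{A_{t\theta}\}_{0\le t\le1}$ are weak equivalences \cite[\S1]{ELPW}. By (K1), $A_\theta$ is equivalent to $C(\T^2)$.

Give $\T^2$ an invariant flat metric and the associated complex structure. The open Voronoi cell at the identity is equivariantly homeomorphic to $\C$, and its complement is a connected invariant finite graph $X$. The Dolbeault class in $KK^G(C(\T^2),\C)$ restricts to an equivalence on the cell, by Bott periodicity. Hence there is an equivalence $\kappa$ from $D=C(X)\oplus\C$ to $A_\theta$.

The units of the two summands form a basis of $K_0(D)$, and the trace is injective on $K_0(A_\theta)$. Changing the sign of $\kappa$ on a summand if necessary, we may assume that their images have traces $a,b>0$. Put $t=a/(a+b)$, and take $F$ from Lemma \ref{AF} with $\Delta$ a point and $K=\Q+\Q t$. Choose $x_0\in X$ and a projection $p_0\in E_n$ of class $t$. The plain homomorphism $(f,c)\mapsto f(x_0)p_0+c(1-p_0)$ gives $\pi:D\to F_n$. As a map into any $F_m$, $m\ge n$, it is connected, because $X$ is.

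Apply Proposition \ref{simple} with all stages of $D$ equal to $D$. The blocks \eqref{block} are now one-dimensional noncommutative CW complexes. So the simple monotracial limit $B$ has finite decomposition rank, is $\cZ$-stable \cite{Wi}, and lies in $\cC$. The equivalence $\kappa j^{-1}$ from $B$ to $A_\theta$ multiplies traces by $a+b$.

The preimage of $[1]$ in $K_0^G(B)=K_0(B\rtimes G)$ is thus positive on the unique trace of $B\rtimes G$. By strict comparison it is the class of an invariant projection $p\in\End(V)\otimes B$, which we may take in a finite stage. The corner $p(\End(V)\otimes B)p$ lies in $\cC$, its stages are again one-dimensional noncommutative CW complexes, and it has a matching to $A_\theta$. Theorem \ref{classify} gives the first assertion.

For the second, it is enough to treat $G=\Z_3$. An automorphism of a circle algebra acts on $K_1$ by a signed permutation of the natural basis. For an action of $\Z_3$, the group $K_1$ is therefore a direct sum of copies of $\Z$ and $\Z[\Z_3]$, and $H^1(\Z_3,K_1)=0$. This vanishing passes to inductive limits. But $K_1(A_\theta)\cong\Z[\omega]$, where the generator acts by $\omega=e(1/3)$, and
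\[
H^1(\Z_3,\Z[\omega])=\Z[\omega]/(1-\omega)\cong\Z_3\neq0.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
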